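\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage{hyperref}
\renewcommand\le\leqslant
\renewcommand\ge\geqslant
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\bfR}{\mathbf{R}}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
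\newtheorem{maincorollary}[maintheorem]{Corollary}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title[Quantum $R$-matrices with two spectral parameters]{Quantum $R$-matrices with two spectral parameters and their reduction to difference form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study regular formal solutions $R(x,y)$ of the quantum Yang--Baxter equation on a space of any finite dimension $n$. We do not assume that $R$ depends on $x-y$, converges, or has a classical limit.

Every solution becomes rational on a projective variety. For a dualizable solution, a power of the crossing transformation acts on this variety through a commutative algebraic group. We deduce that there is a number $N$, depending only on $n$, such that every dualizable solution either is $N$-periodic under crossing or has an additive spectral parameter. If the Hamiltonian is non-degenerate, a solution that is not $N$-periodic is equivalent to a rational, trigonometric or elliptic solution of difference form. This is a quantum counterpart of the reduction of classical $r$-matrices to difference form.

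As an application, every fibre functor on the finite-dimensional modules of a quantum affine algebra turns the fundamental $R$-matrices into rational, trigonometric or elliptic ones.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $V$ be a complex vector space of finite dimension $n\ge2$ and let $P$ be the flip of $V\ot V$. A \emph{formal $R$-matrix} on $V$ is a series $R\in\End(V\ot V)[\![x,y]\!]$ with $R(x,x)=P$ that solves the quantum Yang--Baxter equation (QYBE)
\begin{equation}\label{eq:qybe}
R_{12}(x,y)R_{13}(x,z)R_{23}(y,z)=R_{23}(y,z)R_{13}(x,z)R_{12}(x,y).
\end{equation}
Such series define integrable spin chains and quantum groups. The best known ones depend only on $x-y$. The aim of this paper is to determine when this is forced.

For the classical equation the answer is known. Belavin and Drinfeld proved that a non-degenerate solution with values in a simple Lie algebra $\fg$ can be brought to difference form \cite{BD2}, and that it is then elliptic, trigonometric or rational \cite{BD1}. Abedin \cite{A} and Abedin, Maximov, Stolin and Zelmanov \cite{AMSZ} treated formal solutions. The latter authors classified in this way the twists of topological Lie bialgebra structures on $\fg[\![x]\!]$. Their scheme has two steps:
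\begin{enumerate}
\item Attach an algebraic curve to the formal solution;
\item Show that the curve is very special, and read off the form of the solution.
\end{enumerate}
For the quantum equation the reduction to difference form fails.

\begin{example}
The chiral Potts model is parametrized by curves of genus greater than one \cite{CP}. Shastry's $R$-matrix of the Hubbard model is not of difference form \cite{Sh}. Every arc in $\GL_2$ gives a free-fermion six-vertex solution \cite{BBF}, so solutions can even depend on arbitrary functions.
\end{example}

We show that this failure is governed by one explicit transformation. For $T\in\End(V\ot V)$ let $T^t$ be the transpose in the first factor, and put
\[
\kappa(T)\coloneqq(T^{-1})^t,\qquad K\coloneqq\kappa^2 .
\]
We call $K$ the \emph{crossing transformation}; it replaces a module by its double dual. Write $T\sim T'$ if $T'=g_1Tg_1^{-1}h_2$ for some $g,h\in\GL(V)$. Let $L(x)\coloneqq R(x,0)$ be the Lax operator. We say that $R$ is \emph{dualizable} if $\kappa^m(L)$ exists over $\bC(\!(x)\!)$ for all $m\in\bZ$ (cf.\ \cite{Re}). It is \emph{$N$-periodic} if, moreover, $K^N(L)\sim L$ over the algebraic closure of $\bC(\!(x)\!)$. For the six-vertex solution of difference form, $K$ multiplies the spectral parameter by a power of $q$. Periodicity is therefore an intrinsic version of the condition that $q$ is a root of unity.

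The main result is that a dualizable solution without an additive spectral parameter is periodic, with period bounded in terms of $n$. Apart from such periodic solutions, a non-degenerate solution behaves as in the classical case.

Krichever studied \eqref{eq:qybe} by algebraic geometry for $n=2$ \cite{Kr}. Classifications without the difference property are available for small $n$ and prescribed shapes of $R$; see \cite{dL}. The recent criterion of Sanatani, Shiraishi and Ishii \cite{SSI} holds for every $n$, but concerns solutions of difference form. The closest earlier work is that of Maillard \cite{Ma} and Bellon, Maillard and Viallet \cite{BMV}. They observed that inversion and partial transposition act on an algebraic variety of solutions, and that an infinite orbit excludes curves of higher genus. We build on this idea. What has to be proved is that a formal solution has such a variety, that the action comes from an algebraic group, and that this group produces the difference property.

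\subsection{Structure of the paper}
Section~\ref{sec:formal} introduces Hamiltonians, additive parameters and equivalence of formal $R$-matrices. Section~\ref{sec:crossing} collects the properties of crossing. The following theorem needs no assumption on the Hamiltonian.

\begin{maintheorem}\label{thm:A}
For every $n$ there is an integer $N=N(n)\ge1$ such that the following holds for every formal $R$-matrix $R$ on $V$.
\begin{enumerate}
\item There are an irreducible variety $Y\subseteq\bP(\End(V\ot V))$ containing the arc $L(x)$ and a rational solution $\cR$ of QYBE on $Y\times Y$, regular at $(P,P)$, such that $R(x,y)$ is a scalar multiple of $\cR(L(x),L(y))$.
\item If $R$ is dualizable, then $Y$ can be chosen so that $K^N$ acts on it as an element of a connected commutative algebraic group, which acts rationally on $Y$ and preserves $\cR$.
\item If $R$ is dualizable, then it is $N$-periodic or has an additive parameter.
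\end{enumerate}
\end{maintheorem}

We call $R$ \emph{non-degenerate} if the image of its Hamiltonian $P\,\partial_xR(0,0)$ in $\mathfrak{pgl}(V)\ot\mathfrak{pgl}(V)$ is a non-degenerate tensor. The next theorem holds under a weaker open condition, which we call centrality (Section~\ref{sec:ham}).

\begin{maintheorem}\label{thm:B}
Let $R$ be a dualizable formal $R$-matrix that is non-degenerate or, more generally, central. If $R$ is not $N(n)$-periodic, then it is equivalent to a rational, trigonometric or elliptic solution of the form $\Lambda(x-y)$.
\end{maintheorem}

The three types are defined in Section~\ref{sec:class}, where we also derive two applications. The first is a quantum version, at numerical $q$, of the trichotomy for twists in \cite{AMSZ}. A Drinfeld twist gives a fibre functor, and we allow arbitrary fibre functors. They need not preserve dimensions or be compatible with shifts of the spectral parameter.

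\begin{maintheorem}\label{thm:C}
Let $M$ be a fundamental module of a quantum affine algebra, with $q$ transcendental, or the vector module of the Yangian of $\mathfrak{sl}_m$ $(m\ge2)$, $\mathfrak{so}_m$ $(m\ge5)$ or $\mathfrak{sp}_m$ $(m\ge4)$. For every fibre functor $\cF$ on the category of finite-dimensional modules, the induced formal $R$-matrix on $\cF(M)$ is equivalent to a rational, trigonometric or elliptic solution of difference form.
\end{maintheorem}

The second concerns quantizations of formal classical $r$-matrices.

\begin{maincorollary}\label{cor:D}
Let $R=1+\hbar r(x,y)+O(\hbar^2)$ solve \eqref{eq:qybe}. Assume that $r-P/(x-y)$ is a power series in $x,y$ and that $(x-y)R$ is a power series in $x,y,\hbar$. Then, over the algebraic closure of $\bC(\!(\hbar)\!)$, a scalar multiple of $R$ is equivalent to a rational, trigonometric or elliptic solution of difference form.
\end{maincorollary}

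Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:proof}. We do not classify the periodic solutions or list the solutions within each type, and our bound $N(n)$ is not explicit.

\section{Formal $R$-matrices}\label{sec:formal}
In this section we allow the spectral parameters $s,t$ to be tuples of formal variables. The definition of a formal $R$-matrix is unchanged. For $\check R\coloneqq PR$, QYBE reads
\begin{equation}\label{eq:braid}
\check R_{23}(s,t)\check R_{12}(s,w)\check R_{23}(t,w)=\check R_{12}(t,w)\check R_{23}(s,w)\check R_{12}(s,t).
\end{equation}
We will use repeatedly that $W_{12}=W_{23}$ forces $W$ to be a scalar.

\subsection{Hamiltonians}\label{sec:ham}
For a formal vector field $a$, write $a_s$ and $a_t$ for its action on the first and second parameter. The \emph{Hamiltonian} in the direction $a$ is
\[
H^a(s)\coloneqq a_s\check R(s,t)|_{t=s}.
\]
Put $\fp\coloneqq\End(V)/\bC\cong\mathfrak{sl}(V)$, and let $\bar H^a$ be the image of $H^a$ in $\fp\ot\fp$. Thus $\bar H^a=0$ means that $H^a=A_1+B_2$ for some $A,B$.

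\begin{lemma}\label{lem:ham}
\begin{enumerate}
\item The product $R(s,t)R_{21}(t,s)$ is a scalar.
\item Let $a,b$ be constant vector fields and $Z^{ab}\coloneqq-a_sb_t\check R|_{t=s}$. Then
\begin{equation}\label{eq:second}
[H^a_{12},H^b_{23}]-[H^b_{12},H^a_{23}]=(H^bH^a-Z^{ab})_{12}-(H^aH^b-Z^{ab})_{23}.
\end{equation}
In particular, $[\bar H^a_{12},\bar H^b_{23}]=[\bar H^b_{12},\bar H^a_{23}]$ in $\fp^{\ot3}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $U(s,t)$ be the product in (1). QYBE with equal first and third parameters gives $U_{12}(s,t)=U_{23}(t,s)$. Hence $U$ acts trivially on both factors. For (2), put $s=t+\epsilon a$ and $w=t-\delta b$ in \eqref{eq:braid} and compare the coefficients of $\epsilon\delta$. The right-hand side of \eqref{eq:second} vanishes in $\fp^{\ot3}$.
\end{proof}

Let $R$ depend on one variable and put $\bar H\coloneqq\bar H^{\partial_x}(0)$. We call $R$ \emph{central} if $\bar H\ne0$ and every solution $B\in\fp\ot\fp$ of
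\begin{equation}\label{eq:central}
[\bar H_{12},B_{23}]=[B_{12},\bar H_{23}]
\end{equation}
is a multiple of $\bar H$.

\begin{lemma}\label{lem:central}
A non-degenerate formal $R$-matrix is central.
\end{lemma}
\begin{proof}
Write $B=(\alpha\ot1)\bar H=(1\ot\beta)\bar H$ with $\alpha,\beta\in\End(\fp)$. Then \eqref{eq:central} says that $[p,\alpha q]=[\beta p,q]$ for all $p,q\in\mathfrak{sl}(V)$. The form $\omega(p,q,r)=\tr([p,q]r)$ is alternating, so
\[
\omega(p,\alpha q,r)=\omega(\beta p,q,r)=-\omega(\beta p,r,q)=-\omega(p,\alpha r,q)=\omega(p,q,\alpha r).
\]
Therefore $[p,q]=0$ implies $[p,\alpha q]=0$. By the double centralizer theorem, $\alpha q$ is a polynomial in $q$. In particular, every nilpotent $q$ of rank one is an eigenvector of $\alpha$. These matrices form an irreducible variety spanning $\mathfrak{sl}(V)$, so $\alpha$ is a scalar.
\end{proof}

The next lemma follows from Sutherland's equation \cite{Su}. It shows that directions with $\bar H^\eta=0$ are trivial.

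\begin{lemma}\label{lem:suth}
Let $\eta$ be a vector field with $H^\eta=A_1(s)+B_2(s)$. There is $c\in\End(V)[\![s,t]\!]$ such that
\begin{align}
\eta_sR&=[R,A_1(s)]+R\,c_2(s,t),\label{eq:first}\\
\eta_tR&=[R,A_2(t)]-c_1(t,s)R+\lambda(s,t)R,\label{eq:secondvar}
\end{align}
where $\lambda$ is a scalar series.
\end{lemma}
\begin{proof}
Put $T(s)=R(s,t)$. By QYBE,
\[
\check R_{12}(s,s')T_{13}(s)T_{23}(s')=T_{13}(s')T_{23}(s)\check R_{12}(s,s').
\]
Apply $\eta_s$, set $s'=s$, and write $\dot T=\eta_sT$. We get
\[
T_{13}^{-1}\bigl(\dot T+[A_1,T]\bigr)_{13}=\bigl(\dot T-[B_1,T]\bigr)_{23}T_{23}^{-1}.
\]
The left-hand side acts trivially on the second factor and the right-hand side on the first. Hence both equal $c_3$ for some $c$, which is \eqref{eq:first}. Equation \eqref{eq:secondvar} follows because $R(s,t)$ is proportional to $R_{21}(t,s)^{-1}$.
\end{proof}

\subsection{Equivalences}
Two formal $R$-matrices in one variable are \emph{equivalent} if
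\[
\widetilde R(x,y)=\rho(x,y)\,J_{21}(y,x)^{-1}R(\chi(x),\chi(y))\,J(x,y),\qquad J(x,y)=g(x)\ot h(x,y).
\]
Here $\rho$ is an invertible scalar series, $\chi$ is a coordinate transformation, and $g,h$ are formal series with values in $\GL(V)$. The case $h(x,y)=g(y)$ is the usual gauge transformation. A general $h$ is needed to remove, for example, an external field of the six-vertex model that varies with the spectral parameter.

We say that $R$ \emph{has an additive parameter} if there is a formal $R$-matrix $\bfR((u,x),(v,y))$ with the following properties: it depends on $u,v$ only through $u-v$, it is a scalar multiple of $R(x,y)$ at $u=v$, and $\bar H^{\partial_u}\neq0$.

\section{Crossing}\label{sec:crossing}
The map $\kappa$ is birational, with inverse $T\mapsto(T^t)^{-1}$. A direct calculation gives
\begin{equation}\label{eq:equiv}
K(g_1Tg_1^{-1}h_2)=g_1K(T)g_1^{-1}h_2,
\end{equation}
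so $K$ respects the relation $\sim$. We will also use the function
\[
\Phi(T)\coloneqq\det(T^t)/\det(T).
\]
It does not change when $T$ is multiplied, on either side, by an invertible operator $g\ot h$. The operator $P^t$ has rank one. Hence, for dualizable $R$, the series $\Phi(L(x))$ is non-zero and vanishes at $x=0$. In particular, it is not constant.

\subsection{Intertwiners}
For $T,T'\in\End(V\ot V)$ put
\[
I(T,T')\coloneqq\{S\in\End(V\ot V)\mid S_{12}T_{13}T'_{23}=T'_{23}T_{13}S_{12}\}.
\]
By QYBE, $R(x,y)\in I(L(x),L(y))$.

\begin{lemma}\label{lem:cross}
\begin{enumerate}
\item For invertible $S,T$, we have $S\in I(T,T')$ if and only if $\kappa(S)\in I(\kappa(T),T')$.
\item We have $I(K(T),K(T'))=I(T,T')$ whenever $K(T)$ and $K(T')$ are defined.
\item If $R$ is dualizable, then $I(K^i(L(x)),K^j(L(y)))\ne0$ for all $i,j\in\bZ$.
\end{enumerate}
\end{lemma}
\begin{proof}
The relation defining $I(T,T')$ is equivalent to $T'_{23}S_{12}^{-1}T_{13}^{-1}=T_{13}^{-1}S_{12}^{-1}T'_{23}$. Transposing the first factor gives (1). It is also equivalent to $S_{12}T_{23}^{\prime-1}T_{13}^{-1}=T_{13}^{-1}T_{23}^{\prime-1}S_{12}$. Transposing the first two factors shows that $I(\kappa(T),\kappa(T'))$ consists of the full transposes of the elements of $I(T,T')$. This gives (2).

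For (3), note that $R(x,y)$ is defined over the local ring $\bC[\![x,y]\!]_{(y)}$ and reduces to $L(x)$. Hence all $\kappa^m(R(x,y))$ exist. By (1) and (2), the space in question contains $K^{i-j}(R(x,y))$.
\end{proof}

\subsection{Poles}
Both hypotheses of Theorem~\ref{thm:B} can be tested on the poles of the matrices $\kappa^m(L)$. We call $R$ \emph{non-resonant} if it is dualizable and, for all large $m$, the matrix $\kappa^m(L)$ is a scalar multiple of a matrix that is invertible over $\bC[\![x]\!]$.

\begin{lemma}\label{lem:poles}
\begin{enumerate}
\item $R$ is non-degenerate if and only if $\kappa^{-1}(L)=(L^t)^{-1}$ exists and has a simple pole at $x=0$.
\item A non-resonant $R$ is not $N$-periodic for any $N$.
\end{enumerate}
\end{lemma}
\begin{proof}
Identify $V^*\ot V$ with $\End(V)$. Then $(P(a\ot b))^t$ is the map $X\mapsto\tr(bX)a$. So $P^t$ has kernel $\mathfrak{sl}(V)$ and cokernel $\fp$. In $L^t=P^t+x(PH)^t+\dots$, the linear term induces the map $\mathfrak{sl}(V)\to\fp$ given by the tensor $\bar H$. The inverse of $L^t$ has a simple pole exactly when this map is bijective. This proves (1).

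For large $m$, both $K^m(L)$ and $K^m(L)^t=\kappa^{2m-1}(L)^{-1}$ are scalar multiples of matrices invertible over $\bC[\![x]\!]$. They have the same entries, so $\Phi(K^m(L))$ is a unit. If $R$ were $N$-periodic, then $\Phi(K^{jN}(L))=\Phi(L)$ for all $j$, and this series vanishes at $x=0$.
\end{proof}

\begin{example}\label{ex:yang}
For Yang's solution $R=x-y+P$, the matrix $K(L)$ is proportional to $x-n+P$. This solution is non-degenerate and non-resonant.

For the orthogonal and symplectic solutions, a multiple of $R$ equals $1-P/u+Q/(u-k)$, where $u=x-y$, $Q$ has rank one and $k=n/2\mp1$. Up to a scalar and a change of basis, $\kappa$ shifts $u$ by $k$. The operator $\bar H$ has eigenvalues $-1\pm k^{-1}$. So these solutions are non-degenerate and non-resonant for $k>1$.
\end{example}

\begin{example}
Let $T$ be a six-vertex matrix with non-zero weights satisfying the free-fermion condition $a_1a_2+b_1b_2=c_1c_2$. Up to a scalar, $K$ changes the signs of $c_1$ and $c_2$. Hence $K(T)\sim T$, and the corresponding solutions are $1$-periodic.
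\end{example}

\section{Classification of formal $R$-matrices}\label{sec:class}
\subsection{The three types}
Let $\Lambda(x-y)$ be a formal $R$-matrix. We call it
\begin{description}
\item[Rational] if the entries of $\Lambda(u)$ are rational functions of $u$;
\item[Trigonometric] if they are rational functions of $e^u$;
\item[Elliptic] if they are restrictions of rational functions on a commutative algebraic group to a one-parameter subgroup, where the group is an extension of an elliptic curve by a connected affine group, and $\Phi(\Lambda(u))$ is a non-constant elliptic function.
\end{description}
In the last case the entries are rational expressions in $\wp$, $\wp'$, $\zeta$, $u$ and functions $e^{cu}\sigma(u+a)/\sigma(u)$; see \cite{Se}. We will prove the following refinement of Theorem~\ref{thm:B}.

\begin{theorem}\label{thm:class}
Let $R$ be central, dualizable and not $N(n)$-periodic. Then $R$ is equivalent to a solution $\Lambda(x-y)$ of one of the three types. If the type is elliptic and $\bar H$ has a finite stabilizer in $\PGL(V)\times\PGL(V)$, then the entries of $\Lambda$ are elliptic functions.
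\end{theorem}

\subsection{Twists of quantum affine algebras and Yangians}
Let $U$ be one of the Hopf algebras in Theorem~\ref{thm:C}. Let $M_x$ be the $U$-module $M[\![x]\!]$ obtained by shifting the spectral parameter; in the quantum affine case the shift is $z=e^x$. The standard formal $R$-matrix $R$ on $M$ is the one for which $\check R(x,y)\colon M_x\ot M_y\to M_y\ot M_x$ is $U$-linear.

A \emph{fibre functor} $\cF$ is an exact faithful linear monoidal functor from finite-dimensional $U$-modules to finite-dimensional vector spaces. We extend it to $U$-modules $E$ that are free of finite rank over a power series ring by $\cF(E)\coloneqq\varprojlim\cF(E/\mathfrak m^kE)$. By exactness, $\cF(E)$ is free, and the extension commutes with tensor products and base change. Choose an isomorphism $\cF(M_x)\cong\cF(M)[\![x]\!]$. Then
\[
R^{\cF}(x,y)\coloneqq P\,\cF(\check R(x,y))
\]
is a formal $R$-matrix on $\cF(M)$. There is no a priori reason for it to be of difference form or to converge.

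\begin{proof}[Proof of Theorem~\ref{thm:C}]
Write $\cD$ for the duality functor. The matrices $\kappa^{\pm1}(L)$ are obtained from the morphism $PL\colon M_x\ot M\to M\ot M_x$ by inversion and composition with evaluation and coevaluation maps. By induction, $P\kappa^m(L)$ is a morphism
\[
(\cD^mM)_x\ot M\longrightarrow M\ot(\cD^mM)_x
\]
over $\bC(\!(x)\!)$, whenever it exists.

We first check that $R$ is non-degenerate and non-resonant. For Yangians this is Example~\ref{ex:yang}. For quantum affine algebras we use the following facts from \cite{KKOP1,KKOP2}. For simple modules $M',M''$, the morphisms $M'_z\ot M''\to M''\ot M'_z$ over $\bC(z)$ form a line spanned by an isomorphism. Normalize it to be regular and non-zero at $z=1$. The order of the pole of its inverse is a symmetric invariant $\fd(M',M'')$. Every fundamental module is a root module: $M\ot M$ is simple, and $\fd(M,\cD^mM)$ equals $1$ for $m=\pm1$ and $0$ otherwise.

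The first fact shows inductively that all $\kappa^m(L)$ exist. Since $L^t$ is regular and non-zero at $x=0$, its inverse has a pole of order $\fd(\cD^{-1}M,M)=1$. So $R$ is non-degenerate by Lemma~\ref{lem:poles}. It is non-resonant because $\fd(\cD^mM,M)=0$ for $m\ge2$.

The functor $\cF$ preserves duals, evaluation, coevaluation and inverses. It therefore sends $\kappa^m(L)$ to $\kappa^m(R^{\cF}(x,0))$. It also preserves orders of poles, because a morphism vanishes modulo $x$ if and only if its image does. Thus $R^{\cF}$ is non-degenerate and non-resonant. The claim follows from Lemmas~\ref{lem:central} and~\ref{lem:poles} and Theorem~\ref{thm:class}.
\end{proof}

\begin{remark}
The proof applies to every root module. It uses $\cF$ only on the rigid abelian tensor subcategory generated by the modules $M_x/x^kM_x$.
\end{remark}

\subsection{Quantizations of formal $r$-matrices}
\begin{proof}[Proof of Corollary~\ref{cor:D}]
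Put $\widehat R=(x-y)R$. The operator $S=\hbar^{-1}P\widehat R(x,x)=1+O(\hbar)$ satisfies $S_{23}S_{12}S_{23}=S_{12}S_{23}S_{12}$. If $S$ is a scalar multiple of $1+\hbar^kS'+\dots$, this relation gives $S'_{12}=S'_{23}$. By induction, $S=c(x)$ is a scalar. Hence
\[
\widetilde R(x,y)\coloneqq\frac{\widehat R(\hbar x,\hbar y)}{\hbar\,c(\hbar x)}
\]
is a formal $R$-matrix over $\bC[\![\hbar]\!]$ that reduces to Yang's solution modulo $\hbar$. It is therefore non-degenerate and dualizable over $\bC(\!(\hbar)\!)$. The series $\Phi(K^m(\widetilde R(x,0)))$ reduce to the functions $\Phi(x-mn+P)$, which are pairwise distinct. So $\widetilde R$ is not periodic. The algebraic closure of $\bC(\!(\hbar)\!)$ is isomorphic to $\bC$ as a field, and the three types are defined in terms of algebraic groups. Thus Theorem~\ref{thm:class} applies.
\end{proof}

\section{Algebro-geometric proof of the classification}\label{sec:proof}
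Put $\bP\coloneqq\bP(\End(V\ot V))$. The space $I(T,T')$ depends only on the classes of $T,T'$ in $\bP$, and $I(T,T')\ne0$ is a closed condition. Near $P$ we lift points of $\bP$ to matrices by the normalization $\tr(PT)=n^2$. We rescale $R$ so that it is normalized in the same way.

\subsection{Geometrization of formal $R$-matrices}
We call an irreducible closed subvariety $Y\subseteq\bP$ \emph{admissible} if $P\in Y$ and $I(T,T')\ne0$ for all $T,T'\in Y$.

\begin{proposition}\label{prop:geom}
Let $Y$ be admissible. On a Zariski neighbourhood of $(P,P)$ in $Y\times Y$, the space $I(T,T')$ is spanned by an invertible normalized matrix $\cR(T,T')$ that is regular in $(T,T')$. It satisfies QYBE and
\[
\cR(T,T)=P,\qquad\cR(T,P)=T.
\]
Moreover, there is a rational map $\psi\colon\bP\times\bP\dashrightarrow\bP$, regular at $(P,P)$, such that
\begin{equation}\label{eq:psi}
T=\psi\bigl(\cR(T,T'),\cR(P,T')\bigr).
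\end{equation}
\end{proposition}
\begin{proof}
An operator on $V^{\ot k}$ that acts trivially on the last factor and commutes with a cyclic permutation of all factors is a scalar. The space $P\cdot I(P,P)$ consists of the $S$ for which $S_{12}$ commutes with the $3$-cycle $P_{13}P_{23}$. Hence $I(P,P)=\bC P$.

Choose $n^4-1$ of the linear equations defining $I(T,T')$ that are independent at $(P,P)$, and let $\psi(T,T')$ be their common solution. Near $(P,P)$ it is invertible, and it spans $I(T,T')$ whenever this space is non-zero. Let $\cR$ be its restriction to $Y\times Y$. The two displayed identities hold because $P\in I(T,T)$ and $T\in I(T,P)$.

Both sides of QYBE for $\cR$ intertwine $T_{14}T'_{24}T''_{34}$ with $T''_{34}T'_{24}T_{14}$. At $(P,P,P)$ such intertwiners form a line, since $P_{14}P_{24}P_{34}$ is a $4$-cycle. So the two sides are proportional near this point. The factor is a root of unity, as one sees by taking determinants, and it equals $1$ at $(P,P,P)$. Since $Y^3$ is irreducible, QYBE holds.

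Finally, QYBE for the triple $(T,P,T')$ says that $T=\cR(T,P)$ lies in $I(\cR(T,T'),\cR(P,T'))$. This gives \eqref{eq:psi}.
\end{proof}

Let $X_0\subseteq\bP$ be the Zariski closure of the arc $L(x)$. It is irreducible and contains $L(0)=P$. The pair $(L(x),L(y))$ maps to the generic point of $X_0\times X_0$, and $R(x,y)\in I(L(x),L(y))$. Hence $X_0$ is admissible. For any admissible $Y\supseteq X_0$ we have
\begin{equation}\label{eq:pull}
R(x,y)=\cR(L(x),L(y)).
\end{equation}
This proves Theorem~\ref{thm:A}.(1).

\subsection{A variety of bounded degree}
The map $K^m$, for $m\geq 1$, is an open embedding of the set where $T,\kappa(T),\dots,\kappa^{2m-1}(T)$ are invertible. We say that $Y$ is \emph{$K^m$-stable} if it meets this set and $K^m$ maps the intersection into $Y$. Then $K^m$ is a birational self-map of $Y$.

\begin{lemma}\label{lem:bounded}
There is a number $D$, depending only on $n$, such that for every dualizable $R$ the variety $X_0$ lies in a $K^{D!}$-stable admissible variety $Y$ of degree at most $D$.
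\end{lemma}
\begin{proof}
Let $\Omega\subset\bP$ be the set of complex points at which all $\kappa^m$, $m\in\bZ$, are defined. It is a countable intersection of open sets, and $K$ is a bijection of $\Omega$. Since $\bC$ is uncountable, $\Omega$ is dense in every irreducible variety that is not contained in the complement of one of these open sets. This applies to the closure $X_m$ of $K^m(L(x))$ for every $m\in\bZ$.

Call $T,T'\in\Omega$ \emph{compatible} if $I(T,T')\ne0$ and $I(T',T)\ne0$. This relation is symmetric, and it is $K$-invariant by Lemma~\ref{lem:cross}.(2). For $\Sigma\subseteq\Omega$, let $\Sigma^\perp$ be the set of points of $\Omega$ compatible with all points of $\Sigma$. Take
\[
\Sigma\coloneqq\bigcup_{m\in\bZ}X_m\cap\Omega,\qquad Z\coloneqq\Sigma^{\perp\perp}.
\]
Lemma~\ref{lem:cross}.(3) gives $\Sigma\subseteq\Sigma^\perp$, and hence $\Sigma\subseteq Z\subseteq\Sigma^\perp$. So any two points of $Z$ are compatible. Moreover, $K(Z)=Z$ because $K(\Sigma)=\Sigma$.

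For fixed $T'$, compatibility with $T'$ is expressed by the vanishing of minors of size $n^4$ of matrices that are linear in $T$. Thus $Z=Z'\cap\Omega$, where $Z'\subseteq\bP$ is cut out by forms of degree $n^4$. By B\'ezout's theorem, the sum of the degrees of the irreducible components of $Z'$ is bounded by a number $D$ depending only on $n$. The closure of $Z$ is the union of the components that meet $\Omega$. The map $K$ permutes these at most $D$ components birationally. Any one of them containing $X_0$ can serve as $Y$.
\end{proof}

\subsection{The group generated by crossing}
By a \emph{rational action} on $Y$ we mean a regular action on a variety birational to $Y$. We use Weil's regularization theorem \cite{We} in the following form; see also \cite[Section~2]{Ca}. If the degrees of the iterates $\gamma^j$, $j\in\bZ$, of a birational self-map $\gamma$ of an irreducible projective variety are bounded, then $\gamma$ is an element of an algebraic group acting rationally on this variety.

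\begin{proposition}\label{prop:group}
Fix $D,m\ge1$. There is $k\ge1$, depending only on $n,D,m$, with the following property. For every $K^m$-stable admissible $Y$ of degree at most $D$, a connected commutative algebraic group $G$ acts rationally on $Y$ so that
\begin{enumerate}
\item $\cR(gT,gT')=\cR(T,T')$ for $g\in G$;
\item some element of $G$ acts as $K^{mk}$;
\item the action map $G\times Y\dashrightarrow Y$ is regular at $(e,P)$.
\end{enumerate}
\end{proposition}
\begin{proof}
First fix $Y$ and put $\gamma=K^m|_Y$. By Lemma~\ref{lem:cross}.(2), $\gamma$ preserves $\cR$. If $g$ is any birational map preserving $\cR$, then \eqref{eq:psi} gives
\begin{equation}\label{eq:action}
gT=\psi\bigl(\cR(T,g^{-1}T'),\cR(P,T')\bigr)
\end{equation}
for general $T'$. As a function of $T$, the right-hand side has degree bounded independently of $g$. Hence the iterates of $\gamma$ have bounded degree, and $\gamma$ lies in an algebraic group acting rationally on $Y$. Let $G$ be the identity component of the closure of $\langle\gamma\rangle$. It is commutative, it preserves $\cR$, and it contains $\gamma^k$ for some $k$. This gives (1) and (2) with $k$ depending on $Y$.

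The varieties $Y$ in the statement form a constructible subset of a finite union of Chow varieties. Apply the preceding paragraph to the geometric generic point of an irreducible locally closed part of this subset; its field is isomorphic to $\bC$. The group, the birational model, the action and the element $\gamma^k$ are defined over a finite extension of the function field. So they spread out, and the same $k$ gives (1) and (2) on a dense open subset of this part. By Noetherian induction, finitely many values of $k$ suffice. We take their product.

Finally, (3) follows from (1). Choose a general $T'$ such that the action is regular at $(e,T')$, the map $\cR$ is regular at $(P,T')$, and $\psi$ is regular at $(\cR(P,T'),\cR(P,T'))$. Each of these is a non-empty open condition on $T'$. Then the right-hand side of \eqref{eq:action} is regular at $(g,T)=(e,P)$.
\end{proof}

Take $D$ from Lemma~\ref{lem:bounded}, $m=D!$ and $k$ from Proposition~\ref{prop:group}, and put
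\[
N(n)\coloneqq mk .
\]
This proves Theorem~\ref{thm:A}.(2).

\subsection{Additive parameters}
From now on $R$ is dualizable, and $Y$ and $G$ are as above. By Proposition~\ref{prop:group}.(3), the formula
\[
M(u,x)\coloneqq\exp(u)L(x),\qquad u\in\Lie G,
\]
defines a formal map to $Y$ centred at $P$. Put
\[
\bfR((u,x),(v,y))\coloneqq\cR(M(u,x),M(v,y)).
\]
This is a formal $R$-matrix. Since $G$ is commutative and preserves $\cR$, it depends on $u,v$ only through $u-v$. At $u=v$ it equals $R(x,y)$ by \eqref{eq:pull}, and at $(v,y)=(0,0)$ it equals $M(u,x)$. Its Hamiltonians $H^\xi(x)$, for $\xi\in\Lie G$, and $H^{\partial_x}(x)$ do not depend on $u$.

\begin{lemma}\label{lem:orbit}
Let $G_1\subseteq G$ be a connected closed subgroup such that $\bar H^\xi=0$ for all $\xi\in\Lie G_1$. Then $gL\sim L$ and $gP\sim P$ for general $g\in G_1$.
\end{lemma}
\begin{proof}
By \eqref{eq:first}, the series $T=M(\tau\xi,x)$ satisfies $\partial_\tau T=[T,A_1]+Tc_2$. Hence $T=a_1^{-1}L(x)a_1b_2$, where $\partial_\tau a=aA$, $\partial_\tau b=bc$, and $a=b=1$ at $\tau=0$.

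The class of $L$ under $\sim$ is an orbit of an algebraic group, so it is open in its closure. We have shown that the rational map $g\mapsto gL$ sends all formal one-parameter subgroups of $G_1$ into this orbit. So it sends $G_1$ into the closure of the orbit. It sends $e$ to $L$, and therefore sends a general element into the orbit. The same argument at $x=0$ applies to $P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}.(3)]
If $\bar H^\xi\ne0$ for some $\xi$, the restriction of $\bfR$ to $u,v\in\bC\xi$ provides an additive parameter. Suppose that $\bar H^\xi=0$ for all $\xi$, and let $g_0\in G$ act as $K^N$. For general $g\in G$, Lemma~\ref{lem:orbit} gives $gL\sim L$ and $(g_0g)L\sim L$. By \eqref{eq:equiv},
\[
K^N(L)\sim K^N(gL)=(g_0g)L\sim L.\qedhere
\]
\end{proof}

\subsection{Reduction to difference form}
Assume now that $R$ is central and not $N$-periodic. The solutions of \eqref{eq:central} form a line at $x=0$. By semicontinuity, the same holds for $\bar H^{\partial_x}(x)$ over $\bC(\!(x)\!)$. Lemma~\ref{lem:ham} and $\bar H^{\partial_x}(0)\neq0$ then give
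\[
\bar H^\xi(x)=f_\xi(x)\,\bar H^{\partial_x}(x),\qquad f_\xi\in\bC[\![x]\!].
\]
The series $f_\xi$ is linear in $\xi$. By the preceding proof, it is non-zero for some $\xi$. Let $\Lambda(g)\coloneqq gP$. This is a rational map on $G$, regular at $e$, with
\begin{equation}\label{eq:lambda}
\cR(\Lambda(g),\Lambda(g'))=\Lambda(g-g'),
\end{equation}
where we write $G$ additively. In particular, $\Lambda(\exp((x-y)\xi))$ is a formal $R$-matrix for every $\xi$.

\begin{proposition}\label{prop:reduce}
If $f_\xi\ne0$, then $f_\xi(0)\ne0$ and $R$ is equivalent to $\Lambda(\exp((x-y)\xi))$.
\end{proposition}
\begin{proof}
Restrict $\bfR$ to the line $\bC\xi$, with coordinate $u$, and write $f=f_\xi$. The vector field $\eta=\partial_u-f(x)\partial_x$ has $\bar H^\eta=0$. By Lemma~\ref{lem:suth} and the invariance of $\Phi$, both $\eta_s$ and $\eta_t$ annihilate $\Phi(\bfR)$. So does $\partial_u+\partial_v$. Therefore
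\[
\bigl(f(x)\partial_x+f(y)\partial_y\bigr)\Phi(R(x,y))=0 .
\]
If $f(0)=0$, then setting $y=0$ gives $f(x)\,\partial_x\Phi(L(x))=0$. This is impossible, since $\Phi(L(x))$ is not constant. Hence $f(0)\ne0$, and after a coordinate transformation we may assume that $f=1$.

Put $s=(\tau x,(1-\tau)x)$, $t=(\tau y,(1-\tau)y)$ and $R^\tau(x,y)\coloneqq\bfR(s,t)$. The coefficients of this series are polynomials in $\tau$, and
\[
R^0=R,\qquad R^1=\Lambda(\exp((x-y)\xi)).
\]
Since $\partial_\tau R^\tau=x\,\eta_s\bfR+y\,\eta_t\bfR$, Lemma~\ref{lem:suth} gives
\[
\partial_\tau R^\tau=R^\tau\,W(x,y)-W_{21}(y,x)\,R^\tau+y\lambda R^\tau,
\]
where
\[
W(x,y)\coloneqq xA(s)\ot1+1\ot\bigl(yA(t)+xc(s,t)\bigr).
\]
The series $W$ has no constant term in $x,y$. So the equation $\partial_\tau J=JW$, with $J=1$ at $\tau=0$, has a unique solution whose coefficients are polynomials in $\tau$. By the form of $W$, this solution is $J=g(x)\ot h(x,y)$. It follows that $R^\tau$ is a scalar multiple of $J_{21}(y,x)^{-1}R^0(x,y)J(x,y)$. Setting $\tau=1$ completes the proof.
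\end{proof}

\subsection{The type of the solution}
\begin{proof}[Proof of Theorem~\ref{thm:class}]
By Proposition~\ref{prop:reduce}, the subspace
\[
\mathfrak n\coloneqq\{\xi\in\Lie G\mid f_\xi=0\}
\]
is the kernel of $\xi\mapsto f_\xi(0)$, so it is a hyperplane. Consider the rational function $\varphi=\Phi\circ\Lambda$ on $G$. If $\xi\in\mathfrak n$, then $\xi\varphi=0$ by \eqref{eq:first}. If $\xi\notin\mathfrak n$, then $\varphi(\exp(x\xi))$ equals $\Phi(L(x))$ up to a coordinate transformation, and so $\xi\varphi\ne0$. Hence $\mathfrak n=\Lie G'$, where $G'$ is the identity component of the group of translations fixing $\varphi$. The quotient $G/G'$ is a connected algebraic group of dimension one. It is therefore $\mathbb G_a$, $\mathbb G_m$ or an elliptic curve.

\emph{Case 1: $G/G'$ is affine.} Let $G_{\mathrm{aff}}$ be the largest connected affine subgroup of $G$. By Chevalley's theorem, $G/G_{\mathrm{aff}}$ is complete. So $G_{\mathrm{aff}}$ maps onto $G/G'$. The group $G_{\mathrm{aff}}$ is a product of copies of $\mathbb G_a$ and $\mathbb G_m$, and one of the factors is not contained in $G'$. Let $\xi$ be its standard generator. Then $\Lambda(\exp(u\xi))$ is a rational function of $u$ or of $e^u$. By Proposition~\ref{prop:reduce}, $R$ is equivalent to this rational or trigonometric solution.

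\emph{Case 2: $G/G'$ is an elliptic curve.} By Lemma~\ref{lem:orbit}, for general $k\in G'$ we have $\Lambda(k)\sim P$, that is,
\[
P\Lambda(k)=a(k)\ot b(k)
\]
with rational maps $a,b\colon G'\dashrightarrow\PGL(V)$. Compare the first and the third tensor factors in \eqref{eq:braid}. We get $a(k+k')=a(k')a(k)$ and $b(k+k')=b(k)b(k')$. So $a$ and $b$ extend to homomorphisms of algebraic groups.

Let $G''$ be the identity component of their common kernel. Then $G'/G''$ is affine. For $k\in G''$ we have $\Lambda(k)=P$, and \eqref{eq:lambda} gives
\[
\Lambda(g-k)=\cR(\Lambda(g),P)=\Lambda(g).
\]
Thus $\Lambda$ descends to $G/G''$, which is an extension of the elliptic curve $G/G'$ by a connected affine group. The function $\varphi$ descends to $G/G'$ and is not constant. So for any $\xi_0\notin\mathfrak n$ the solution $\Lambda(\exp(u\xi_0))$ is elliptic, and it is equivalent to $R$.

It remains to treat the case where $\bar H$ has a finite stabilizer. Let $\xi\in\mathfrak n$, and write $H=H^{\xi_0}(0)$ and $H^\xi(0)=A_1+B_2$. Apply \eqref{eq:second} to the directions $\xi_0,\xi$. The term $Z$ is symmetric in them, because $\bfR$ depends only on $u-v$. Adding the same identity with the two directions exchanged shows that $HH^\xi+H^\xi H-2Z$ is a scalar. Hence \eqref{eq:second} becomes
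\[
[H_{12},A_2]+[H_{23},B_2]+\tfrac12[H,A_1+B_2]_{12}+\tfrac12[H,A_1+B_2]_{23}=0 .
\]
Projecting the first two factors to $\fp$ gives
\[
\bigl(\ad A\ot1+1\ot\ad(2A+B)\bigr)\bar H=0 .
\]
So $A$ and $B$ are scalars. They are the derivatives of $a$ and $b$ in the direction $\xi$. Therefore $G''=G'$, and $\Lambda$ descends to the elliptic curve $G/G'$.
\end{proof}

Together with Lemma~\ref{lem:central}, this proves Theorem~\ref{thm:B}.

\end{document}
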